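\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\OC}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\wg}{\widehat{\mathfrak{g}}}
\newcommand{\wh}{\widehat{\mathfrak{h}}}
\newcommand{\wb}{\widehat{\mathfrak{b}}}
\newcommand{\wn}{\widehat{\mathfrak{n}}_-}
\newcommand{\wR}{\widehat{R}}
\newcommand{\wS}{\widehat{S}}
\newcommand{\wW}{\widehat{W}}
\newcommand{\wPhi}{\widehat{\Phi}}
\newcommand{\oA}{\overline{A}}
\newcommand{\oB}{\overline{B}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oS}{\overline{S}}
\newcommand{\orho}{\overline{\rho}}
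\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\del}{\Delta}
\newcommand{\rdel}{\overline{\Delta}}
\newcommand{\rnab}{\overline{\nabla}}
\newcommand{\uH}{\underline{H}}
\newcommand{\uP}{\underline{P}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\grk}{grk}
\DeclareMathOperator{\IC}{IC}

\begin{document}

\title[The restricted Jantzen conjecture]{The Jantzen conjecture for restricted Verma modules of regular highest weight at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{critical level, restricted Verma modules, Jantzen filtration, periodic polynomials}

\begin{abstract}
We determine the Jantzen filtration of a restricted Verma module over an untwisted affine Kac-Moody algebra for every regular critical highest weight, integral or not. If the weight is deformed in a rational direction of its own Weyl chamber, the filtration is the radical filtration, and the multiplicities in its layers are given by Lusztig's periodic polynomials. This refines K\"ubel's sum formula. We also show that the direction $\orho$ can produce layers which are not semisimple.
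\end{abstract}

\maketitle

\section{Introduction}

Let $\wg$ be the untwisted affine Kac-Moody algebra of a simple Lie algebra $\g$. For a weight $\lam$ of critical level, the restricted Verma module $\rdel(\lam)$ arises from the Verma module by killing the homogeneous elements of non-zero degree in the Feigin-Frenkel center. K\"ubel \cite{Ku} deformed $\lam$ to $\lam+t\orho$, where $\orho$ is half the sum of the positive roots of $\g$. He proved that the resulting Jantzen filtration satisfies
\begin{equation}\label{sum}
\sum_{i>0}\ch\rdel(\lam)^i=\sum_{\al\in R(\lam)^+}\sum_{i>0}\left(\ch\rdel(\al\downarrow^{2i-1}\lam)-\ch\rdel(\al\downarrow^{2i}\lam)\right).
\end{equation}

Such a formula does not determine the individual layers. For ordinary Verma modules they are described by Jantzen's conjecture. In finite type this is a theorem of Beilinson and Bernstein \cite{BB}; see \cite{S3,Ku2,W} for a second approach and \cite{Sh} for affine algebras at negative level. At the critical level, Feigin and Frenkel conjectured that the total multiplicities $[\rdel(\lam):L(\mu)]$ are values of periodic polynomials. Arakawa and Fiebig \cite{AF1} proved this for subgeneric blocks and for antidominant $\mu$, and regular integral blocks were studied geometrically in \cite{FG,BLin}. We know of no earlier description of the restricted Jantzen layers beyond the subgeneric case in \cite{Ku}.

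We prove the restricted Jantzen conjecture for all regular critical $\lam$. Deform $\lam$ to $\lam+t\gamma$, where $\gamma$ is a rational direction of level zero in the Weyl chamber of $\lam+\rho$, for example the finite part of $\lam+\rho$. Theorem \ref{main} states that the filtration $\rdel(\lam)^i_\gamma$ obtained in this way satisfies
$$\rdel(\lam)^i_\gamma=\rad^i\rdel(\lam),\qquad \sum_{i\geq0}[\rdel(\lam)^i_\gamma/\rdel(\lam)^{i+1}_\gamma:L(\mu)]\,v^i=p_{\lam,\mu}(v).$$
Here $p_{\lam,\mu}$ is a finite sum of periodic polynomials, defined in (\ref{pdef}). The derivative at $v=1$ computes the left hand side of (\ref{sum}). The value at $v=1$ is the Feigin-Frenkel multiplicity formula for regular weights, which we do not assume. The same polynomials describe the Loewy layers of baby Verma modules \cite{AK}.

The theorem covers K\"ubel's direction $\orho$ when $\lam$ is dominant or antidominant. It does not extend to this direction in general: for $\g=\mathfrak{sl}_4$ and a regular integral $\lam$ we find a layer that is not semisimple (Theorem \ref{counter}). That Jantzen filtrations of $\mathfrak{sl}_4$ depend on the direction was observed by Williamson \cite{W}. Unlike (\ref{sum}), our theorem does not include singular weights. We have not been able to treat them.

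The proof has three steps. First we construct wall crossing functors from complex powers of Chevalley generators, a device taken from \cite{MFF,M}. Second, we use them and a Whittaker functor (cf.\ \cite{Ba}) to turn Soergel bimodules into restricted projective objects. Their homomorphisms are computed in codimension one by the method of \cite{AJS}; closely related constructions for modular representations are due to Fiebig \cite{F1} and Abe \cite{Abe}. Third, we identify the Jantzen filtration with the relative position of two hyperbolic restrictions of an intersection complex, and compute it with the relative hard Lefschetz theorem. This step is a variant of the fundamental example of \cite{BL}, as used in \cite{S3}. Similar comparisons for quiver representations appear in \cite{FH,Dr}.

\section{Preliminaries}

This section fixes notation and states the known results that we use.

\subsection{Restricted Verma modules}

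As in \cite{Ku}, we write $\h\subset\g$ and $\wh\subset\wb\subset\wg$ for the Cartan and Borel subalgebras, $R\subset\wR$ for the root systems and $\widehat\Pi$ for the simple affine roots. Let $\wn$ be the sum of the negative root spaces. The invariant form identifies $\wh$ with $\wh^*$, and the central element $c$ with the imaginary root $\delta$.

A weight $\lam$ is \emph{critical} if $(\lam+\rho|\delta)=0$. Put $R(\lam)=\{\al\in R\mid\langle\lam+\rho,\al^\vee\rangle\in\Z\}$, and let $W(\lam)$ and $\wW(\lam)$ be the groups generated by the reflections in $R(\lam)$ and in $R(\lam)+\Z\delta$. We call $\lam$ \emph{regular}, \emph{dominant} or \emph{antidominant} if the numbers $\langle\lam+\rho,\al^\vee\rangle$, $\al\in R(\lam)^+$, are all $\neq0$, $\geq0$ or $\leq0$, respectively. For regular $\lam$, exactly one of $s_\al\cdot\lam$ and $s_{\delta-\al}\cdot\lam$ is smaller than $\lam$. It is denoted by $\al\downarrow\lam$.

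Let $\wS$ be the symmetric algebra of $\wh$, with $\wh$ in degree $2$, and let $A$ be its localization at the ideal generated by $\wh$. Put $\oS=\wS/c\wS$ and $\oA=A/cA$. For an $A$-algebra $C$ with structure map $\tau$, the category $\OC_C$ consists of the locally $\wb\otimes C$-finite $\wg\otimes C$-modules that are direct sums of weight spaces $M_\mu$, on which $H\in\wh$ acts as $\mu(H)+\tau(H)$. It contains the Verma modules $\del_C(\mu)$. We omit the index when $C$ is the residue field $\C$ of $A$.

A module over $\oA$ with critical weights is \emph{restricted} if the homogeneous elements of non-zero degree in the Feigin-Frenkel center kill it. If $M\in\OC_A$ has critical weights, $\overline M$ denotes the largest restricted quotient of $M/cM$. For an $\oA$-algebra $C$ put $\rdel_C(\mu)=\overline{\del_A(\mu)}\otimes C$, and let $\rnab_C(\mu)$ be its contravariant dual.

\begin{thm}[\cite{AF1,AF2,F2}]\label{AF}
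Let $\mu$ and $\nu$ be regular critical weights.
\begin{enumerate}
\item The character of $\rdel_\K(\mu)$ is the same for all fields $\K$. Hence the weight spaces of $\rdel_{\oA}(\mu)$ are free of finite rank.
\item Let $\K$ be the residue field of a prime $\p\subset\oA$ of height at most one. If $\p=(\al)$ with $\al\in R(\mu)^+$, then $\rdel_\K(\mu)$ has the two composition factors $L_\K(\mu)$ and $L_\K(\al\downarrow\mu)$. Otherwise it is simple.
\item The simple subquotients of $\rdel(\mu)$ have highest weights in $\wW(\mu)\cdot\mu$.
\item If $\nu$ is antidominant, $[\rdel(\mu):L(\nu)]$ is $1$ for $\mu\in W(\nu)\cdot\nu$ and $0$ otherwise.
\item Let $\mathcal J\ni\nu$ be the set of weights below one of finitely many given weights. Among restricted modules over $\oA$ with weights in $\mathcal J$, the module $L(\nu)$ has a projective cover. It has a restricted Verma flag in which $\rdel_{\oA}(\mu)$, $\mu\in\mathcal J$, occurs $[\rdel(\mu):L(\nu)]$ times.
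\end{enumerate}
\end{thm}

In these references the derivation in $\wh$ is not deformed. This is immaterial, since one may extend scalars and add a scalar to its action.

\subsection{The Jantzen filtration}

The contravariant form defines a map $\rdel_{\oA}(\lam)\to\rnab_{\oA}(\lam)$. By Theorem \ref{AF}(2), its determinant on each weight space is a unit times a product of roots in $R(\lam)$. In particular $\rnab_{\oA}(\lam)$ is restricted.

Let $\gamma\in\h^*$ be orthogonal to no root of $R(\lam)$. Specialize along $\oA\to C=\C[t]_{(t)}$, $H\mapsto t\gamma(H)$. We define $\rdel(\lam)^i_\gamma$ as the image in $\rdel(\lam)$ of the preimage of $t^i\rnab_C(\lam)$ in $\rdel_C(\lam)$. For $\gamma=\pm\orho$ this is the filtration of \cite{Ku}. The orders of the determinants do not depend on $\gamma$, so (\ref{sum}) holds for every $\gamma$.

We call $\gamma$ \emph{adapted} to $\lam$ if $\langle\gamma,\al^\vee\rangle$ is a positive rational number for all $\al\in R$ with $\langle\lam+\rho,\al^\vee\rangle\in\Z_{>0}$.

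\subsection{Alcoves and periodic polynomials}

From now on we fix a regular antidominant critical weight $\lam_0$ and put
$$\Phi=R(\lam_0),\qquad\wPhi=\Phi+\Z\delta,\qquad W=W(\lam_0),\qquad\wW=\wW(\lam_0).$$
The positive roots in $\wPhi$ make $\wW$ a Coxeter group. Let $w_0$ be the longest element of $W$. The group $\wW$ acts on the real weights $\xi$ with $(\xi|\delta)=1$. We identify $x\in\wW$ with the image under $x$ of the alcove on which the positive roots of $\wPhi$ are positive.

For $\al\in\Phi^+$ let $n_\al(x)=\lceil(\xi|\al)\rceil$, where $\xi$ lies in the alcove $x$, and put $n(x)=\sum_\al n_\al(x)$. Let $\wW_\al$ be the group generated by the $s_{\al+k\delta}$, $k\in\Z$. The function $n_\al$ identifies each coset $\wW_\al x$ with $\Z$. The \emph{generic order} $\prec$ is generated by these orders on the cosets.

An alcove $u$ is \emph{dominant} if it is minimal in $Wu$ for the Bruhat order. Every alcove is a translate of a dominant one. On dominant alcoves $\prec$ is the Bruhat order, and consequently $x\leq w_0u$ implies $x\preceq u$ (see \cite{L} and \cite[Section 4]{S1}).

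Put $\lam_x=x^{-1}\cdot\lam_0$. Then $y\prec x$ implies $\lam_y>\lam_x$. More precisely, write $\wW_\al x=x\wW_{\al'}$ with $\al'\in\Phi^+$. Raising $n_\al$ by one in this coset replaces $\lam_x$ by $\al'\downarrow\lam_x$. A translation of the alcoves changes all $\lam_x$ by the same multiple of $\delta$. Since $\lam_0$ is regular, its stabilizer consists of translations.

The Hecke algebra of $\wW$, with Kazhdan-Lusztig basis $\uH_w$, acts on the free $\Z[v^{\pm1}]$-module on the alcoves. For a simple reflection $r$,
\begin{equation}\label{per}
x\uH_r=\begin{cases}xr+vx&\text{if }xr\succ x,\\ xr+v^{-1}x&\text{if }xr\prec x.\end{cases}
\end{equation}
By \cite{L} (see \cite[Theorem 4.3]{S1}), a certain submodule has a basis $\uP_y=\sum_xp_{x,y}\,x$ consisting of finite sums, with $\uP_1=\sum_{x\in W}v^{\ell(x)}x$. It carries an involution that fixes all $\uP_y$ and is compatible with the involution of the Hecke algebra. The \emph{periodic polynomials} $p_{x,y}$ are translation invariant and vanish unless $x\preceq y$. Moreover $p_{y,y}=1$, and $p_{x,y}\in v\Z[v]$ for $x\neq y$. For $\lam$ and $\mu=\lam_y$ in $\wW\cdot\lam_0$ we define
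\begin{equation}\label{pdef}
p_{\lam,\mu}=\sum_{x:\ \lam_x=\lam}p_{x,y}.
\end{equation}
This is independent of the choice of $y$. For fixed $\lam$ it vanishes for almost all $\mu$.

\section{Wall crossing functors}

Let $\OC_A[\lam]\subset\OC_A$ consist of the modules with weights in $\lam+\Z\wR$. We write the action of $A$ on the right. Let $\psi$ be the character of $\wn$ with value $1$ on all Chevalley generators, and put
$$\V M=\C_\psi\otimes_{U(\wn)}M.$$
Then $\V\del_A(\mu)=A$, and $\V$ is exact on modules with a Verma flag.

\begin{prop}\label{theta}
For each simple reflection $r=s_\beta$ of $\wW$ there are an exact endofunctor $\Theta_r$ of $\OC_A[\lam_0]$ and a natural transformation $\eta:\mathrm{id}\to\Theta_r$ with the following properties.
\begin{enumerate}
\item $\Theta_r$ is self-adjoint and commutes with $M\mapsto\overline M$.
\item Let $r\cdot\mu<\mu$. Then $\Theta_rL(\mu)=0$. For $\nu\in\{\mu,r\cdot\mu\}$ there is an exact sequence
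$$0\to\del_A(\mu)\to\Theta_r\del_A(\nu)\to\del_A(r\cdot\mu)\to0,$$
whose first map is $\eta$ if $\nu=\mu$. The endomorphism induced by $b\in A=\End\del_A(\nu)$ acts as $b$ on the factor $\del_A(\nu)$ and as $r(b)$ on the other.
\item There is a natural isomorphism $\V\Theta_rM\cong\V M\otimes_{A^r}A$, under which $\V\eta$ is $m\mapsto m\beta\otimes1+m\otimes\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: construction for $\beta\in\widehat\Pi$.} Let $e,h,f$ span the corresponding subalgebra $\mathfrak s\cong\mathfrak{sl}_2$, and let $a\in A$ be the image of $h$. An index $f$ denotes Ore localization at $f$. For a central variable $z$, the formula
$$\phi_z(u)=\sum_{k\geq0}\binom zk(\operatorname{ad}f)^k(u)f^{-k}$$
defines an automorphism of $U(\wg)_f[z]$, which is conjugation by $f^z$ for integers $z$. It satisfies $\phi_z(H)=H+z\beta(H)$ for $H\in\wh$. It fixes the Casimir element $\Omega=4fe+(h+1)^2$, and it preserves $U(\wn)_f[z]$ and its character $\psi$.

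Let $\widetilde M=M_f\otimes_{A^r}A$. Write $a$ and $a'$ for the actions of $a$ on the first and second factor, and put $z=(a'-a)/2$. We let $u\in\wg$ act through $\phi_z(u)$, and $A$ through the second factor. Then $\widetilde M$ is again a sum of weight spaces. Define
$$\Theta_rM=\{m\in\widetilde M\mid e^jm=0\text{ for }j\gg0\}.$$
The nilradical of the minimal parabolic subalgebra of $\beta$ acts locally nilpotently on $\widetilde M$, so $\Theta_rM$ lies in $\OC_A[\lam_0]$. Since $z(a+a')=0$, a suitable scalar multiple of $m\mapsto(a+a')m$ defines $\eta$.

The functor commutes with direct limits and with multiplication by $c$. If $cM=0$, the Feigin-Frenkel center acts on $M_f[z]$ in the same way before and after the twist. Indeed, this holds for integers $z$, and the twisted action on any vector is polynomial in $z$. So $\Theta_r$ commutes with $M\mapsto\overline M$ once it is known to be exact.

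\emph{Step 2: exactness, (2) and (3).} Let $M_k$ be the part of $M$ on which $h+1$ acts as $k+a$. On it we have
\begin{equation}\label{cas}
4^jf^je^j=\prod_{i=0}^{j-1}\left(\Omega-(k+2i+a)^2\right).
\end{equation}
As $e$ is locally nilpotent, the $\mathfrak s$-module $M$ splits as $\bigoplus_{n\geq0}M(n)$. Here $M(0)$ is killed by $\Omega-a^2$, and for $n>0$ the operator $y=(\Omega-n^2-a^2)/2n$ satisfies $y^2=a^2$ on $M(n)$. Moreover $M(n)_k=0$ unless $k\in n-2\Z_{\geq0}$, and $M(n)_k=M_f(n)_k$ for $k\leq-n$.

Let $n>0$ and $V=M_f(n)_k$. On $\widetilde M(n)_k=V\oplus Va'$, the operator $4fe=\Omega-(k+a')^2$ equals $2n(y\mp a')$ for $k=\pm n$ and is invertible otherwise. The kernel of $y\mp a'$ is the image of $y\pm a'$ and is isomorphic to $V$. Hence
\begin{equation}\label{spaces}
\Theta_rM(n)_k=\begin{cases}0&\text{if }k>n,\\ (y+a')V&\text{if }-n<k\leq n,\\ V\oplus Va'&\text{if }k\leq-n.\end{cases}
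\end{equation}
The first and last line also hold for $n=0$. So $\Theta_r$ is exact and $(\Theta_rM)_f=\widetilde M$. Localization at $f$ and the twist do not change $\V$, which gives (3).

We have $L(\mu)_f=0$ if $r\cdot\mu<\mu$. For a Verma module over the Levi subalgebra $\wh+\mathfrak s$ we have $V=A$ and $y=\pm a$, and the rest of (2) can be read off from (\ref{spaces}). The general case follows because $\Theta_r$ commutes with parabolic induction. Indeed, the twisted localization commutes with it by the PBW theorem, and taking $e$-nilpotent vectors commutes with tensoring by a locally finite $\mathfrak s$-module.

\emph{Step 3: adjunction.} We claim that an $\mathfrak s\otimes A$-linear map $\Theta_rM\to N_f$ lifts uniquely to $N$. On the spaces $\Theta_rM(n)_k$ with $k\leq-n$ this is clear. For $n>0$, the map $e:\Theta_rM(n)_{-n}\to\Theta_rM(n)_{-n+2}$ is onto, and its kernel is the image of $y-a'$. In both $\Theta_rM$ and $N$, the operator $e$ identifies the spaces with $-n<k\leq n$. Finally $y-a$ kills $N(n)_n$, because $e$ does. So the lift extends uniquely.

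In particular, $\Theta_rM$ has no non-zero $\mathfrak s$-linear maps to $f$-torsion modules. The same follows for $\wg\otimes\Theta_rM$, as $\wg$ is locally finite over $\mathfrak s$. So the lift of a $\wg$-linear map is $\wg$-linear. This gives
$$\Hom(\Theta_rM,N)=\Hom(\widetilde M,N_f),\qquad\Hom(M,\Theta_rN)=\Hom(M_f,\widetilde N).$$
Since $A$ is a Frobenius extension of $A^r$, both are subspaces of the $A\otimes_{A^r}A$-module $\Hom_{A^r}(M_f,N_f)$. They are defined by the conditions $u\circ g=g\circ\phi_z(u)$ and $g\circ u=\phi_{-z}(u)\circ g$ for all $u$, which are equivalent.

\emph{Step 4: arbitrary $\beta$.} Let $\al\in\widehat\Pi$ with $\kappa=\langle\lam,\al^\vee\rangle\notin\Z$, and now use the $\mathfrak{sl}_2$-triple of $\al$. For $M\in\OC_A[\lam]$, twist the action of $\wg$ on $M_f$ by $\phi_{-\kappa-a}$ and that of $A$ by $s_\al$. Let $\Psi M\in\OC_A[s_\al\cdot\lam]$ be the $e$-nilpotent part.

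On each $\al$-string the factors in (\ref{cas}) are now pairwise comaximal. So $M$ is a direct sum of $\mathfrak{sl}_2$-Verma modules tensored with $A$-modules. It follows that $M$ is the $e$-nilpotent part of $M_f$ and that $(\Psi M)_f$ is the twist of $M_f$. Hence $\Psi$ is an equivalence, with inverse of the same form. As above, it sends $\del_A(\mu)$ to $\del_A(s_\al\cdot\mu)$, commutes with the center, and twists $\V$ and the action of $A$ by $s_\al$.

If $\beta\notin\widehat\Pi$, choose $\al\in\widehat\Pi$ with $\langle\beta,\al^\vee\rangle>0$. Then $\al\notin\wPhi$, since distinct simple roots of $\wPhi$ pair non-positively. The root $s_\al\beta$ is simple in $s_\al\wPhi$ and has smaller height. By induction on the height we define $\Theta_r=\Psi^{-1}\Theta_{s_\al rs_\al}\Psi$.
\end{proof}

\section{Restricted projective objects}

\subsection{Soergel bimodules}

For a simple reflection $r$ let $B_r=\wS\otimes_{\wS^r}\wS$, with $1\otimes1$ in degree $-1$. We write tensor products of bimodules as products. Let $G\supset T$ be the simply connected group with root system $\Phi$ and a maximal torus. For $w\in\wW$ let $X_w$ be the Schubert variety in the affine flag variety of $G$.

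Take the intersection cohomology of $X_w$, equivariant for $T$ and loop rotation and centered in degree $0$. Extending scalars to $\wS$ gives the Soergel bimodule $B_w$, with the equivariant parameters acting on the left. In the same way $B_{r_1}\cdots B_{r_k}$ comes from a Bott-Samelson variety. Products of the $B_w$ decompose into shifts of the $B_w$ as the products of the $\uH_w$ do. For these facts see \cite{Ha,S2,F1}. A superscript $\emptyset$ means that all roots in $\wPhi$ are inverted. Each Soergel bimodule satisfies $B^\emptyset=\bigoplus_{x\in\wW}B_x^\emptyset$, where $bh=x(h)b$ on $B^\emptyset_x$.

Let $Q$ be the fraction field of $A$. A \emph{marked module} is a module $N\in\OC_A[\lam_0]$ with a Verma flag and with a left action of $\wS$ by endomorphisms. We require that $N\otimes Q$ is a direct sum of modules $\del_Q(\lam_x)$ on which $hm=m\,x^{-1}(h)$. Then $\V N$ is a bimodule, and canonically
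$$N\otimes Q=\bigoplus_x\del_Q(\lam_x)\otimes(\V N\otimes Q)_x.$$
Each $\del_A(\lam_x)$ is marked. Direct summands and the functors $\Theta_r$ preserve marked modules, and
\begin{equation}\label{BS}
\V\,\Theta_{r_k}\cdots\Theta_{r_1}\del_A(\lam_0)=B_{r_1}\cdots B_{r_k}\otimes_{\wS}A.
\end{equation}

\subsection{Homomorphisms}

We need Shapovalov elements with the following normalization (cf.\ \cite{MFF}).

\begin{lemma}\label{shap}
Let $\beta$ be a positive real root and $m>0$. On the hyperplane $\langle\mu+\rho,\beta^\vee\rangle=m$ there is a polynomial function $\theta$ with values in $U(\wn)_{-m\beta}$ such that $\theta(\mu)$ defines a map $\del(s_\beta\cdot\mu)\to\del(\mu)$ and $\psi(\theta(\mu))=1$.
\end{lemma}

\begin{proof}
For simple $\beta$ take a power of the Chevalley generator. Otherwise choose $\al\in\widehat\Pi$, with generator $f$, such that $k=\langle\beta,\al^\vee\rangle>0$. Let $\theta'$ belong to $s_\al\beta$, and put
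$$\theta(\mu)=f^{mk}\phi_j(\theta'(s_\al\cdot\mu)),\qquad j=-\langle\mu+\rho,\al^\vee\rangle.$$
Then $\psi(\theta)=1$. If $j$ is a positive integer, $f^j$ embeds $\del(\mu)$ in $\del(s_\al\cdot\mu)$, and $\theta f^j=f^{j+mk}\theta'$ creates a singular vector. Its weight is negative on $\al^\vee$, so it vanishes in the quotient, on which $f$ is locally nilpotent. Thus $\theta(\mu)\in U(\wn)$ for a Zariski dense set of $\mu$, and the lemma follows.
\end{proof}

\begin{lemma}\label{two}
Let $\beta\in\wPhi$ be positive, $\mu\in\wW\cdot\lam_0$ and $s_\beta\cdot\mu<\mu$. Let $\p$ be the prime $(\beta)$ or $(\beta,c)$ of $A$. Consider extensions over $A_\p$
$$0\to\del_{A_\p}(\mu)\otimes K\to E\to\del_{A_\p}(s_\beta\cdot\mu)\otimes K'\to0,$$
with $K$ and $K'$ free, such that $\beta$ times the projections onto the two isotypic parts of $E\otimes Q$ preserve $E$. Let $E_1$ and $E_2$ be two such extensions.
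\begin{enumerate}
\item A homomorphism over $Q$ maps $E_1$ into $E_2$ if and only if it maps $\V E_1$ into $\V E_2$.
\item Let $\p=(\al,c)$ and $s_\beta\cdot\mu=\al\downarrow\mu$. A homomorphism over the fraction field of $\oA$ maps $\overline E_1$ into $\overline E_2$ if and only if the corresponding pair of maps on multiplicity spaces sends $\V E_1/c\V E_1$ into $\V E_2/c\V E_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By assumption, $E$ is the preimage of the graph of a homomorphism
$$\del_{A_\p}(s_\beta\cdot\mu)\otimes K'\to\del_{A_\p}(\mu)\otimes\beta^{-1}K/K.$$
Over the fraction field of $A_\p/(\beta)$ the only integral roots are $\pm\beta$. By the determinant formula \cite{KK}, the homomorphisms between the two Verma modules over this field form a line. Since $\psi(\theta)=1$, those over $A_\p/(\beta)$ are the multiples of $\theta$. So the map above is $\theta\otimes\varphi$ with $\varphi:K'\to\beta^{-1}K/K$, and $\V E$ is the preimage of the graph of $\varphi$. Both conditions in (1) say that the two maps on multiplicity spaces are integral and intertwine $\varphi_1$ and $\varphi_2$.

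The sequence splits after inverting $\beta$, and restricted Verma modules are torsion free. So it remains exact under $E\mapsto\overline E$, and $\overline E$ is described in the same way by the map induced by $\theta\otimes\varphi$. For (2) it suffices to show that $\theta$ is non-zero in $\rdel_\K(\mu)$, where $\K$ is the residue field of $\p$. The kernel of $\del_\K(\mu)\to\rdel_\K(\mu)$ is filtered by quotients of modules $\rdel_\K(\mu-k\delta)$ with $k>0$. By Theorem \ref{AF}(2) it has no subquotient $L_\K(\al\downarrow\mu)$, so it does not contain the singular vector $\theta$.
\end{proof}

For a marked module $N$ put $V=\V N/c\V N$. Let $V_\mu$ be the sum of the $x$-components of $V^\emptyset$ with $\lam_x=\mu$; the proof below shows that $V^\emptyset=\bigoplus_\mu V_\mu$. For $\al\in\Phi^+$, consider the elements of $V\otimes\oA_{(\al)}$ supported on the weights $\al\downarrow^k\mu$ with $k\in\Z_{\leq1}$. Let $V^\al_\mu$ be their image under the projection to the two components $\mu$ and $\al\downarrow\mu$.

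\begin{prop}\label{hom}
Let $N$ and $N'$ be marked modules.
\begin{enumerate}
\item Every bimodule map $\V N\to\V N'$ comes from a unique homomorphism of marked modules.
\item The module $\oN$ has a restricted Verma flag. Homomorphisms $\oN\to\oN'$ are the same as families of $\oA^\emptyset$-linear maps $\xi_\mu:V_\mu\to V'_\mu$ such that $(\xi_\mu,\xi_{\al\downarrow\mu})$ maps $V^\al_\mu$ into $V'^\al_\mu$ for all $\al$ and $\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
For a prime $\p\subset A$ let $\wW_\p$ be the group of all $x$ with $x(h)-h\in\p$ for all $h\in\wh$. It equals $\{1,s_\beta\}$ for $\p=(\beta)$ with $\beta\in\wPhi$, is trivial for the other primes of height one, and equals $\wW_\al$ for $\p=(\al,c)$. By the Chinese remainder theorem for the left action, $N_\p$ is a direct sum of submodules indexed by the cosets $x\wW_\p$. Each has a Verma flag in which higher weights come first.

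If $x$ and $xs_\beta$ are neighbours in such a coset, the corresponding subquotient satisfies the hypothesis of Lemma \ref{two}. Indeed, $m\mapsto x(h)m-mh$ is zero on the $x$-part and is multiplication by $s_\beta(h)-h$ on the other part.

All weight spaces are free, so integrality can be tested at the primes of height one. Hence Lemma \ref{two}(1) proves (1). We also see that $N^\emptyset=\bigoplus_x\del_{A^\emptyset}(\lam_x)\otimes(\V N)^\emptyset_x$. So a Verma flag ordered by weights splits over $A^\emptyset$. As in Lemma \ref{two}, it induces a restricted Verma flag of $\oN$.

Over the fraction field of $\oA$ the restricted Verma modules are simple. So the families $(\xi_\mu)$ are the homomorphisms over $\oA^\emptyset$, and it remains to test integrality at the primes $(\al)$. Localize there and consider the summand belonging to one chain $\dots<\mu_{i}<\mu_{i+1}<\cdots$ with $\mu_i=\al\downarrow\mu_{i+1}$. Let $\oN_{\geq i}$ be the step of the flag with highest weights $\geq\mu_i$. By Lemma \ref{two}(2), the condition in (2) says that $\xi$ is integral on all $\oN_{\geq i}/\oN_{\geq i+2}$. It is therefore necessary.

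Suppose it holds but $\xi$ is not integral. Take the least $k>0$ for which $\al^k\xi$ is integral, and let $\zeta\neq0$ be the reduction of $\al^k\xi$ modulo $\al$. Then $\zeta$ maps $\oN_{\geq i}$ into $\oN'_{\geq i+2}$ modulo $\al$, for all $i$. The image of $\zeta$ has some composition factor $L_\K(\mu_i)$. By Theorem \ref{AF}(2), this module occurs in the reduction of neither $\oN/\oN_{\geq i}$ nor $\oN'_{\geq i+2}$. This is a contradiction.
\end{proof}

\subsection{Projective objects}

By (\ref{BS}) and Proposition \ref{hom}(1), each Soergel bimodule $B$ determines a marked module $N(B)$ with $\V N(B)=B\otimes A$. We have $N(BB_r)=\Theta_rN(B)$.

\begin{prop}\label{proj}
For every dominant alcove $u$, the module $\oN(B_{w_0u})$ is projective among restricted modules over $\oA$.
\end{prop}

\begin{proof}
The flag of $P=\oN(B_{w_0})$ contains each $\rdel_{\oA}(\lam_x)$, $x\in W$, once. If $x\neq1$, choose a simple reflection $r\in W$ with $xr<x$. Then $\Theta_rL(\lam_x)=0$. Since $B_{w_0}$ is a summand of $B_{w_0}B_r$ up to shift, $P$ is a summand of $\Theta_rP$. Adjunction gives $\Hom(P,L(\lam_x))=0$.

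So $P$ has simple top $L(\lam_0)$, and for every large $\mathcal J$ it is a quotient of the projective cover in Theorem \ref{AF}(5). By Theorem \ref{AF}(4) the two flags have the same factors, so the two modules agree. As $P$ is finitely generated, it is projective without truncation. Finally, the $\Theta_r$ preserve projectives, and $B_{w_0u}$ is a summand of some $B_{w_0}B_{r_1}\cdots B_{r_k}$.
\end{proof}

\section{The restricted Jantzen conjecture}

We can now state the main result. Every regular critical weight lies in $\wW\cdot\lam_0$ for a suitable $\lam_0$.

\begin{thm}\label{main}
Let $\lam$ be a regular critical weight and let $\gamma$ be adapted to $\lam$.
\begin{enumerate}
\item We have $\rdel(\lam)^i_\gamma=\rad^i\rdel(\lam)$ for all $i\geq0$. In particular, the Jantzen layers are semisimple and independent of $\gamma$.
\item The module $\rdel(\lam)$ has finite length, and for all $\mu\in\wW(\lam)\cdot\lam$
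$$\sum_{i\geq0}[\rdel(\lam)^i_\gamma/\rdel(\lam)^{i+1}_\gamma:L(\mu)]\,v^i=p_{\lam,\mu}(v).$$
\end{enumerate}
\end{thm}

\subsection{Three lattices}

Let $B$ be a Soergel bimodule and $\oB=B/cB$. For $\al\in\Phi^+$ let $\oB^\al$ be its localization at the prime $(\al)$ of the left action. It splits according to the cosets $\wW_\al x$. The summand for $\wW_\al x=x\wW_{\al'}$ is also a summand of the right localization at $(\al')$, since both are the localization at the same prime of $\oS\otimes\oS$.

We define graded lattices $\Lam_x\subset\Lam'_x$ and $\Lam^-_x$ in $\oB^\emptyset_x$, as intersections over $\al\in\Phi^+$ of their localizations at $(\al)$. These localizations consist of the $x$-components of those elements of $\oB^\al$ that are supported on the $y\in\wW_\al x$ with
$$n_\al(y)\leq n_\al(x),\qquad n_\al(y)\leq n_\al(x)+1,\qquad n_\al(y)\geq n_\al(x),$$
respectively. For $P=\oN(B)$ let $\Lam_\lam(P)$ and $\Lam'_\lam(P)$ be the direct sums of the $\Lam_x$ and of the $\Lam'_x$ with $\lam_x=\lam$. A star denotes the dual for the right action.

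\begin{lemma}\label{lattices}
The map $\Hom(P,\rdel_{\oA}(\lam))\to\Hom(P,\rnab_{\oA}(\lam))$ is the inclusion $\Lam'_\lam(P)^*\subset\Lam_\lam(P)^*$, tensored with $\oA$.
\end{lemma}

\begin{proof}
Over the fraction field, a homomorphism is a linear form on $V_\lam$. The description of the first space is Proposition \ref{hom}(2) for $N'=\del_A(\lam)$. A homomorphism lands in $\rnab_{\oA}(\lam)$ if and only if it is integral on the weight space $P_\lam$. At each prime $(\al)$, this weight space lies in the step of the flag with highest weights $\geq\lam$. Its image in $V_\lam$ is therefore the localization of $\Lam_\lam(P)$.
\end{proof}

\begin{lemma}\label{dihedral}
Let $B=B_{w_0u}$ with $u$ dominant. Then $\Lam'_x=\prod_{\al\in\Phi^+}\al^{-n_\al(x)}\,\Lam^-_x$.
\end{lemma}

\begin{proof}
Fix $\al$ and put $\mathfrak q=(\al,c)$. The group $\wW_\al$ is infinite dihedral, with simple reflections $s_\al$ and $s_{\delta-\al}$. For $z\in\wW_\al$ and $y\in\wW$ with $n_\al(y)=1$, let $B(z,y)$ be the image of
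$$\wS_{\mathfrak q}\otimes\wS\to\prod_{z'\leq z}\wS_{\mathfrak q},\qquad g\otimes h\mapsto(g\cdot z'y(h))_{z'},$$
where $z'$ runs through a Bruhat interval of $\wW_\al$. By \cite[Section 4]{S2} this is a localized Soergel bimodule of $\wW_\al$, twisted by $y$.

If $yry^{-1}\notin\wW_\al$, then $B(z,y)B_r=B(z,y)\oplus B(z,yr)$. Otherwise $yry^{-1}$ is a simple reflection of $\wW_\al$, and $B(z,y)B_r$ decomposes by the dihedral multiplication rule. That rule preserves the condition $s_\al z<z$. The localization of $B_{w_0}=\wS\otimes_{\wS^W}\wS$ is a sum of bimodules $B(s_\al,y)$. All $B(z,y)$ have local endomorphism rings. Hence $\wS_{\mathfrak q}\otimes B$ is a direct sum of bimodules $B(z,y)$ with $s_\al z<z$, and we may compute in one of them.

Let $m$ be the length of $z$ in $\wW_\al$. On the support, $j=m-n_\al$ runs from $0$ to $2m-1$. The space $\wh$ is spanned by the invariants of $s_\al$ and of $s_{\delta-\al}$. So $B(z,y)/cB(z,y)$ is the $\oS_{(\al)}$-algebra of functions of $j$ generated by $\lfloor j/2\rfloor\al$ and $\lceil j/2\rceil\al$. Put $p=\lfloor j/2\rfloor\al$ and $q=\lceil j/2\rceil\al-p$. The algebra has the basis
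$$b_{2i+\epsilon}=q^\epsilon\prod_{l=0}^{i-1}(p-l\al),\qquad0\leq i<m,\quad\epsilon\in\{0,1\}.$$
The function $b_j$ vanishes below $j$ and has order $\lceil j/2\rceil$ at $j$. The value $b_{j-1}(j)$ has order $\lfloor j/2\rfloor$ for odd $j$ and is zero for even $j$. The algebra is symmetric under $j\mapsto2m-1-j$. So at $j$ the lattices $\Lam$, $\Lam'$ and $\Lam^-$ are generated by $\al$ to the powers
$$\lceil j/2\rceil,\qquad\lfloor j/2\rfloor,\qquad m-\lceil j/2\rceil.$$
The last two exponents differ by $j-m=-n_\al$.
\end{proof}

\subsection{A hard Lefschetz theorem}

Let $U$ be an irreducible affine variety on which $\C^\times$ acts with a single fixed point $o$. Let $U^+$ and $U^-$ be the attracting and repelling sets, and let $H^\pm$ be the equivariant cohomology of $\IC_U$ with support in $U^\pm$. Write $H_o$ and $H^!_o$ for the equivariant stalk and costalk at $o$. Assume that these four modules are free over $H^*_{\C^\times}(pt)=\C[t]$. By the localization theorem they are lattices in $H_o[t^{-1}]$.

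\begin{lemma}\label{HL}
The lattice $H^+$ has a homogeneous basis $(e_i)$, of degrees $a_i$, such that $(t^{-a_i}e_i)$ is a basis of $H^-$.
\end{lemma}

\begin{proof}
Choose $n>0$ with $t^nH^-\subset tH^+$, and let $U'=U\times\C^n$, with weight one on $\C^n$. The quotient $Y=(U'\setminus(U^-\times0))/\C^\times$ is the Proj of the part of $\C[U']$ of non-negative weight. So $\pi:Y\to U'/\!/\C^\times$ is projective, and $t$ is a non-zero multiple of a relatively ample class. The fibre over the image of $o$ is
$$Z=((U^+\times\C^n)\setminus\{(o,0)\})/\C^\times.$$
Stabilizers are finite on these sets. Hence equivariant cohomology with coefficients in $\IC_{U'}$ computes cohomology with coefficients in $\IC_Y$, up to a shift by one \cite[Section 9]{BL}.

The equivariant cohomology of $\IC_U|_{U^+}$ is $H_o$. By Braden's theorem \cite{Br}, the same cohomology with support in $o$ is $H^-$. The factor $\C^n$ multiplies the groups supported at the fixed point by the Euler class $t^n$. The long exact sequences for removing that point therefore give
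$$H^j_Z(Y,\IC_Y)=(H^+/t^nH^!_o)^{j+n-1},\qquad H^j(Z,\IC_Y)=(H_o/t^nH^-)^{j+n-1}.$$
The image of the first group in the second is $H^+/t^nH^-$.

By the decomposition theorem \cite{BBD}, $\pi_*\IC_Y$ is a sum of shifted simple perverse sheaves. For each simple perverse sheaf other than the skyscraper at $\pi(Z)$, the costalk at this point lies in positive degrees and the stalk in negative degrees. So the image above is the multiplicity space of the skyscraper. By the relative hard Lefschetz theorem \cite{BBD}, $t^j$ maps its part of degree $n-1-j$ isomorphically onto its part of degree $n-1+j$.

Now choose a homogeneous basis $(e_i)$ of $H^+$ such that the $t^{l_i}e_i$ form a basis of $t^nH^-$. Each $e_i$ generates a string of length $l_i\geq1$ in the quotient, and this string is centered at $n-1$. Hence $a_i=n-l_i$.
\end{proof}

From now on we \emph{raise the degrees in $\oB^\emptyset_x$ by $n(x)$}. For a graded free module with generators in degrees $a_i$ we put $\grk=\sum v^{a_i}$.

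\begin{prop}\label{pure}
Let $B=B_w$ with $w=w_0u$ and $u$ dominant.
\begin{enumerate}
\item The lattices $\Lam_x$ and $\Lam'_x$ are graded free. Let $\gamma$ be adapted to $\lam_x$ and specialize the right action along $\gamma$. Then $\Lam_x$ has a homogeneous basis $(e_i)$, of degrees $o_i\geq0$, such that $(t^{-o_i}e_i)$ is a basis of $\Lam'_x$.
\item We have $\sum_x\grk(\Lam_x)\,x=\uP_u+\sum_{y\prec u}m_y\uP_y$ with $m_y\in\Z$.
\end{enumerate}
\end{prop}

\begin{proof}
On the $x$-component, the right specialization along $\gamma$ is the left specialization along $x\gamma$. This is negative and rational on $\Phi^+$, so it is proportional to a regular cocharacter of $T$. The fixed points of that cocharacter in $X_w$ are the $y\leq w$. Its attracting and repelling sets $X^\pm_y$ are the intersections with the semi-infinite orbits. We choose the sign so that the closure of $X^+_y$ lies in the union of the $X^+_{y'}$ with $y'\preceq y$.

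Let $H^\pm_y$ be the $T$-equivariant cohomology of $\IC$ with support in $X^\pm_y$. In a Bott-Samelson resolution the preimage of $X^\pm_y$ is a union of Bia\l ynicki-Birula cells. So the $H^\pm_y$ are free and lie in degrees of one parity. The same is well known for stalks and costalks.

Refine $\prec$ to a total order. By parity, the filtration of $\oB$ by supports in the closed sets $\bigcup_{y'\leq y}X^+_{y'}$ has the free subquotients $\oS\otimes H^+_y$. Thus $\oS\otimes H^+_x$ consists of the $x$-components of the elements of $\oB$ supported at or below $x$. Localizing at each $(\al)$ shows that it equals $\Lam_x$. Likewise $\oS\otimes H^-_x=\Lam^-_x$.

Apply Lemma \ref{HL} to a stable affine neighbourhood of $x$. Together with Lemma \ref{dihedral} it gives (1), with $o_i=a_i+n(x)$. We have $o_i\geq0$ because $\Lam_x\subset\Lam'_x$.

For any Soergel bimodule put $\chi(B)=\sum_x\grk(\Lam_x)\,x$. The fixed points of the Bott-Samelson variety of $r_1,\dots,r_k$ are the sequences $x_0=1,x_1,\dots,x_k$ with $x_i\in\{x_{i-1},x_{i-1}r_i\}$. Each contributes one generator to $H^+_{x_k}$. Its unshifted degree is $\sum\epsilon_i$, where $\epsilon_i=1$ if $x_i\prec x_ir_i$ and $\epsilon_i=-1$ otherwise. Comparison with (\ref{per}) gives $\chi(B_{r_1}\cdots B_{r_k})=\chi(\wS)\uH_{r_1}\cdots\uH_{r_k}$. Hence $\chi(B_y)=\chi(\wS)\uH_y$ for all $y$, and in particular $\chi(B_{w_0})=\uP_1$.

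Since $\uH_w$ is $\uH_{w_0}$ times a self-dual element, $\chi(B_w)$ is a combination of the $\uP_y$ with self-dual coefficients. By (1) no negative power of $v$ occurs in $\chi(B_w)$, so these coefficients are integers. The support lies in $\{x\preceq u\}$, and $\Lam_u$ has rank one because $u\in Ww$. This proves (2).
\end{proof}

\subsection{Graded projective objects}

A \emph{standard projective} is a finite direct sum of modules $\oN(B_{w_0u})\otimes L(k\delta)$, with $u$ dominant and $\lam_0+k\delta\in\wW\cdot\lam_0$. The factor $L(k\delta)$ only relabels the weights. The spaces $V_\mu$ and the lattices $\Lam_\mu\subset\Lam'_\mu$ of a standard projective are graded.

Each lattice $V^\al_\mu$ is homogeneous after a relative shift of its two components. This shift is a difference of two values of $n$, which is translation invariant and so depends only on $\al$ and $\mu$. Hence the conditions in Proposition \ref{hom}(2) are stable under the action of $\C^\times$ given by the gradings. The homomorphisms between standard projectives are therefore spanned over $\oA$ by homogeneous ones, and degrees add under composition.

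Let $P$ be a standard projective. The functor $\Hom(P,\cdot)$ is exact and commutes with base change. So $\Hom(P,\rdel(\lam))=\Lam'_\lam(P)^*\otimes\C$ is graded, and Lemma \ref{lattices} and Proposition \ref{pure}(1) give
\begin{equation}\label{key}
\Hom(P,\rdel(\lam)^i_\gamma)=\Hom(P,\rdel(\lam))_{\geq i}
\end{equation}
for every $\gamma$ adapted to $\lam$. In particular, $\Hom(P,L(\lam))$ is the part of degree $0$. It is dual to the degree $0$ part of $\Lam_\lam(P)$.

\begin{lemma}\label{positive}
The ring $\End(P)$ has no elements of negative degree. Its degree $0$ part is isomorphic to $\prod_\mu\End_\C\Hom(P,L(\mu))$.
\end{lemma}

\begin{proof}
Let $\xi\neq0$ be homogeneous and let $\mu$ be minimal with $\xi_\mu\neq0$. Then $\xi_{\al\downarrow\mu}=0$ for all $\al$, so Proposition \ref{hom}(2) shows
\begin{equation}\label{lowest}
\xi_\mu(\Lam'_\mu)\subset\Lam_\mu.
\end{equation}
The lattice $\Lam'_\mu$ is generated in degrees $\leq0$, and $\Lam_\mu$ lies in degrees $\geq0$. Hence $\deg\xi\geq0$.

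If $\deg\xi=0$, then $\xi_\mu$ kills the generators of negative degree. So it is non-zero on the degree $0$ part of $\Lam_\mu$, and $\xi$ acts non-trivially on $\Hom(P,L(\mu))$. Elements of positive degree act on these spaces by zero. As $P$ is projective, the non-zero spaces $\Hom(P,L(\mu))$ are pairwise non-isomorphic simple $\End(P)$-modules. The claim follows from the density theorem.
\end{proof}

Thus idempotents of degree $0$ split a standard projective into graded projective covers $P(\mu)$ of simple modules. These are unique up to isomorphism of degree $0$. By Proposition \ref{pure}(2), $P(\lam_u)$ is a summand of $\oN(B_{w_0u})$. By translation we obtain $P(\mu)$ for every $\mu\in\wW\cdot\lam_0$.

\begin{lemma}\label{rank}
Both $\Lam_\lam(P(\mu))$ and $\Lam'_\lam(P(\mu))^*$ have graded rank $p_{\lam,\mu}$.
\end{lemma}

\begin{proof}
Let $g_{\lam,\mu}$ be either graded rank. Write $\oN(B_{w_0u})=\bigoplus_\mu P(\mu)^{n_\mu}$. Proposition \ref{pure} gives
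$$\sum_\mu n_\mu\,g_{\lam,\mu}=\sum_\mu m_\mu\,p_{\lam,\mu},\qquad m_\mu=\sum_{y:\ \lam_y=\mu}m_y,$$
where $m_u=1$. Comparing constant terms gives $n_\lam=m_\lam$ for all $\lam$. So $\sum_\mu n_\mu(g_{\lam,\mu}-p_{\lam,\mu})=0$, where $n_{\lam_u}=1$ and all other terms have $\mu>\lam_u$. By translation, such a relation exists with any weight of the orbit in place of $\lam_u$. Both $g_{\lam,\mu}$ and $p_{\lam,\mu}$ vanish unless $\mu\leq\lam$. Descending induction on $\mu$ finishes the proof.
\end{proof}

\subsection{Linear presentations}

Let $\langle k\rangle$ raise degrees by $k$. A graded projective is \emph{generated in degree $k$} if it is a sum of modules $P(\nu)\langle k\rangle$. The induction in the next proof follows the one for Rouquier complexes in \cite{EW}.

\begin{lemma}\label{linear}
The kernel $K(\mu)$ of $P(\mu)\to\rdel_{\oA}(\mu)$ is generated by the images of maps $P(\nu)\to P(\mu)$ of degree one.
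\end{lemma}

\begin{proof}
First let $\mu=\lam_0$, so that $P(\mu)=\oN(B_{w_0})$. The simple quotients of $K(\lam_0)$ are among the $L(\lam_x)$ with $1\neq x\in W$. Choose a simple $r$ with $xr<x$. In the restricted category, adjunction gives $\Ext^1(\Theta_r\rdel_{\oA}(\lam_0),L(\lam_x))=0$. By Proposition \ref{theta}(2), the space
$$\Hom(K(\lam_0),L(\lam_x))=\Ext^1(\rdel_{\oA}(\lam_0),L(\lam_x))$$
is then a quotient of $\Hom(\rdel_{\oA}(\lam_r),L(\lam_x))$. So it vanishes unless $x=r$. A map $K(\lam_0)\to L(\lam_r)$ is given by a linear form on $\Lam_{\lam_r}(P(\lam_0))$, which is generated in degree one. This proves the lemma for $\lam_0$ and its translates.

Next we describe $\Theta_r$ on graded projectives. It replaces $V_\mu$ by $V_\mu\oplus V_{r\cdot\mu}$, with shifts depending only on $\mu$, and it replaces $\xi_\mu$ by $(\xi_\mu,\xi_{r\cdot\mu})$. So it preserves the degrees of homomorphisms. The map $\eta$ has degree one. Given $\nu$, choose $u$ such that $u$ and $ur$ are dominant and $\lam_u$ is a translate of $\nu$. Put $w=w_0u$. Then $P(\nu)$ is a summand of a translate of $\oN(B_w)$, and there are two cases.
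\begin{enumerate}
\item[(a)] If $r\cdot\nu<\nu$, then $wr>w$, and $B_wB_r$ is a sum of unshifted $B_{w_0u'}$. So $\Theta_rP(\nu)$ is generated in degree $0$.
\item[(b)] If $r\cdot\nu>\nu$, then $wr<w$, and $B_w$ is induced from $\wS^r$ on the right. So $B_w\langle1\rangle\to B_wB_r$ is split injective with cokernel $B_w\langle-1\rangle$. By naturality, $\eta:P(\nu)\langle1\rangle\to\Theta_rP(\nu)$ is split injective with a complement generated in degree $-1$.
\end{enumerate}

Now let $\mu=r\cdot\mu'<\mu'$, and suppose that $\rdel_{\oA}(\mu')$ is the cokernel of a degree zero map $P^1\to P(\mu')$ with $P^1$ generated in degree one. By Proposition \ref{theta}(2), $\rdel_{\oA}(\mu)$ is the cokernel of
$$\Theta_rP^1\oplus P(\mu')\langle1\rangle\to\Theta_rP(\mu').$$
By (a) the target is generated in degree $0$. For a summand of $P^1$ of type (b), the image of $\eta$ is mapped into $\eta(P(\mu'))$, so it can be omitted from the source. What remains of the source is generated in degrees $0$ and $1$. The part in degree $0$ maps onto a direct summand of the target. The quotient by this summand is $P(\mu)$, because $\rdel_{\oA}(\mu)$ has simple top. So the lemma holds for $\mu$.

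Along a reduced expression of a dominant alcove $u$ the weights descend from $\lam_0$ to $\lam_u$. Up to translation we thus reach every $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The functor $\Hom(P(\mu),\cdot)$ computes the multiplicity of $L(\mu)$. So (\ref{key}) and Lemma \ref{rank} give the formula in (2). By Theorem \ref{AF}(3) there are no other composition factors, and hence $\rdel(\lam)$ has finite length.

Let $\mathcal E=\bigoplus_{\mu,\nu}\Hom(P(\mu),P(\nu))\otimes\C$. Restricted modules of finite length with composition factors $L(\mu)$, $\mu\in\wW\cdot\lam_0$, are the same as finite dimensional $\mathcal E$-modules. By Lemma \ref{positive}, $\mathcal E$ is non-negatively graded and $\mathcal E_0$ is semisimple. By (\ref{key}), $\rdel(\lam)$ is a graded $\mathcal E$-module whose filtration by degrees is the Jantzen filtration. So the layers are semisimple.

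We show that $\rad\rdel(\lam)$ is generated in degree one. Let $\mu<\lam$. Dualizing quotients of $\rdel(\lam)$ gives submodules of $\rnab(\lam)$, so there are injections
$$\Hom(\rad\rdel(\lam),L(\mu))\hookrightarrow\Ext^1_{\mathcal E}(L(\mu),L(\lam))\hookrightarrow\Hom(K(\mu),L(\lam)).$$
The second exists because $L(\lam)$ does not occur in $\rdel(\mu)$. By Lemma \ref{linear}, the dimension of the last space is at most that of the space of degree one maps $\xi:P(\lam)\to P(\mu)$.

For such a map $\xi\neq0$, let $\nu$ be minimal with $\xi_\nu\neq0$. Then $\nu\geq\lam$. As in (\ref{lowest}), $\xi_\nu$ lies in $\Lam'_\nu(P(\lam))^*\otimes\Lam_\nu(P(\mu))$. If $\nu\neq\lam$, both factors lie in positive degrees by Lemma \ref{rank}, which is impossible. So $\xi\mapsto\xi_\lam$ embeds the degree one maps into the degree one part of $\Lam_\lam(P(\mu))$. Its dimension is the coefficient of $v$ in $p_{\lam,\mu}$, that is, the multiplicity of $L(\mu)$ in the first Jantzen layer. This layer is a semisimple quotient of $\rad\rdel(\lam)$, so it is the whole top of $\rad\rdel(\lam)$.

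The radical of $P(\mu)\otimes\C$ is an extension of $\rad\rdel(\mu)$ by $K(\mu)\otimes\C$, and both are generated in degree one. Hence $\mathcal E$ is generated by $\mathcal E_0$ and $\mathcal E_1$. Since $\rdel(\lam)$ is generated in degree $0$, its radical filtration is its filtration by degrees. This proves (1).
\end{proof}

The grading also yields the analogue of Jantzen's conjecture on homomorphisms between Verma modules.

\begin{cor}
Let $\lam$ be regular and critical and $\mu\in\wW(\lam)\cdot\lam$, and use adapted directions for both weights. Then $\Hom(\rdel(\mu),\rdel(\lam))$ has a basis of maps $g$, each of which satisfies $g(\rdel(\mu)^i)=\operatorname{im}(g)\cap\rdel(\lam)^{i+k}$ for some $k\geq0$ and all $i\geq0$.
\end{cor}

\begin{proof}
Homomorphisms between finite dimensional graded $\mathcal E$-modules are spanned by homogeneous ones. A homomorphism of degree $k$ has the stated property.
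\end{proof}

\section{The direction $\orho$}

Theorem \ref{main} applies to the filtration of \cite{Ku} if $\lam$ is dominant or antidominant, since then $\orho$ or $-\orho$ is adapted. For other weights its conclusion can fail.

\begin{thm}\label{counter}
Let $\g=\mathfrak{sl}_4$, with simple affine roots $\al_0,\dots,\al_3$. Let $\lam$ take the value $-4$ on $\al_1^\vee$ and $0$ on the other simple coroots. Then $\lam$ is critical, integral and regular, and the filtration $\rdel(\lam)^i_{\orho}$ has a layer that is not semisimple.
\end{thm}

\begin{proof}
The values of $\lam+\rho$ on the simple coroots are $(1,-3,1,1)$, which gives the first assertions. Let $\mathfrak l$ be the Levi subalgebra of type $A_3$ with simple roots $(\beta_1,\beta_2,\beta_3)=(\al_2,\al_3,\al_0)$. On their coroots $\lam$ vanishes and $\orho$ takes the values $(1,1,-3)$.

No weight in $\lam-\sum\Z_{\geq0}\beta_i$ is $\leq\lam-\delta$. So these weight spaces of $\rdel(\lam)$ form the Verma module of $\mathfrak l$ with highest weight $(0,0,0)$, with its Jantzen filtration in the direction $(1,1,-3)$. Passing to these weight spaces takes simple subquotients to simple modules or zero.

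Now apply the translation functor of $\mathfrak l$ to the singular weight $(-1,0,-1)$; see \cite{J}. Over $\C[t]_{(t)}$ it is exact and takes the deformed Verma module and its dual to those of the new weight. So it preserves Jantzen filtrations up to a shift of the index. It also preserves semisimple modules. It therefore suffices to find a non-semisimple layer for the highest weight
$$(l_1,l_2,l_3)=(-1+t,\ t,\ -1-3t).$$

Let $m$ be the highest weight vector and consider the weight space with basis
$$u_1=f_1f_3f_2m,\quad u_2=f_1f_2f_3m,\quad u_3=f_3f_2f_1m,\quad u_4=f_2f_1f_3m.$$
Put $p=(l_1+1)/l_1=-t+O(t^2)$ and $q=(l_3+1)/l_3=3t+O(t^2)$. The Gram matrix of the contravariant form is the unit $l_1l_3$ times
$$\begin{pmatrix}tpq&tp&tq&t\\ tp&p(t+1)&t&t+1\\ tq&t&q(t+1)&t+1\\ t&t+1&t+1&t+2\end{pmatrix}.$$
At $t=0$ its radical is spanned by $u_1$ and $u_2-u_3$. The three pairings of these two vectors are, up to the same unit,
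$$tpq,\qquad t(p-q),\qquad(p+q)(t+1)-2t,$$
and all are divisible by $t^2$. So the first two steps $J^1\supset J^2$ of the Jantzen filtration both have dimension $2$ at this weight. By the Shapovalov formula, the determinant is a unit times
$$l_2(l_1+l_2+1)(l_2+l_3+1)(l_1+l_2+l_3+2),$$
which has order $4$. Hence $J^3$ is zero at this weight.

At $t=0$ the vectors $f_1f_2m$ and $u_1=f_3f_1f_2m$ are singular. The first lies in $J^2$, because its lift $f_1f_2m-\frac{t}{t+1}f_2f_1m$ pairs into $t^2\C[t]_{(t)}$ with the whole weight space. In $J^2/J^3$ it generates a highest weight module containing the non-zero singular vector $u_1$ of lower weight. So $J^2/J^3$ is not semisimple.
\end{proof}

\begin{thebibliography}{MFF}
\bibitem[Abe]{Abe} N. Abe, \emph{A Hecke action on $G_1T$-modules}, arXiv:1904.11350.
\bibitem[AJS]{AJS} H. H. Andersen, J. C. Jantzen, W. Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).
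\bibitem[AK]{AK} H. H. Andersen, M. Kaneda, \emph{Loewy series of modules for the first Frobenius kernel in a reductive algebraic group}, Proc. London Math. Soc. 59 (1989).
\bibitem[AF1]{AF1} T. Arakawa, P. Fiebig, \emph{On the restricted Verma modules at the critical level}, Trans. Amer. Math. Soc. 364 (2012), 4683--4712.
\bibitem[AF2]{AF2} T. Arakawa, P. Fiebig, \emph{The linkage principle for restricted critical level representations of affine Kac-Moody algebras}, Compos. Math. 148 (2012).
\bibitem[Ba]{Ba} E. Backelin, \emph{Representation of the category $\OC$ in Whittaker categories}, Internat. Math. Res. Notices (1997).
\bibitem[BB]{BB} A. Beilinson, J. Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. 16 (1993).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BL]{BL} J. Bernstein, V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.
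\bibitem[BLin]{BLin} R. Bezrukavnikov, Q. Lin, \emph{Highest weight modules at the critical level and noncommutative Springer resolution}, arXiv:1108.1906.
\bibitem[Br]{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[Dr]{Dr} J. Droschl, \emph{Generalized Jantzen filtration, hyperbolic restriction, and characteristic cycles}, arXiv:2608.29312.
\bibitem[EW]{EW} B. Elias, G. Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. 180 (2014).
\bibitem[F1]{F1} P. Fiebig, \emph{Sheaves on affine Schubert varieties, modular representations and Lusztig's conjecture}, J. Amer. Math. Soc. 24 (2011).
\bibitem[F2]{F2} P. Fiebig, \emph{On the restricted projective objects in the affine category $\OC$ at the critical level}, arXiv:1103.1540.
\bibitem[FG]{FG} E. Frenkel, D. Gaitsgory, \emph{Localization of $\wg$-modules on the affine Grassmannian}, Ann. of Math. 170 (2009), 1339--1381.
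\bibitem[FH]{FH} R. Fujita, D. Hernandez, \emph{Monoidal Jantzen filtrations}, arXiv:2402.13544.
\bibitem[Ha]{Ha} M. H\"arterich, \emph{Kazhdan-Lusztig-Basen, unzerlegbare Bimoduln und die Topologie der Fahnenmannigfaltigkeit einer Kac-Moody-Gruppe}, thesis, Freiburg, 1999.
\bibitem[J]{J} J. C. Jantzen, \emph{Moduln mit einem h\"ochsten Gewicht}, Lecture Notes in Math. 750, Springer, 1979.
\bibitem[KK]{KK} V. Kac, D. Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. 34 (1979).
\bibitem[Ku]{Ku} J. K\"ubel, \emph{Jantzen sum formula for restricted Verma modules over affine Kac-Moody algebras at the critical level}, arXiv:1212.0150.
\bibitem[Ku2]{Ku2} J. K\"ubel, \emph{Tilting modules in category $\OC$ and sheaves on moment graphs}, arXiv:1202.0326.
\bibitem[L]{L} G. Lusztig, \emph{Hecke algebras and Jantzen's generic decomposition patterns}, Adv. Math. 37 (1980).
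\bibitem[MFF]{MFF} F. Malikov, B. Feigin, D. Fuchs, \emph{Singular vectors in Verma modules over Kac-Moody algebras}, Funct. Anal. Appl. 20 (1986).
\bibitem[M]{M} O. Mathieu, \emph{Classification of irreducible weight modules}, Ann. Inst. Fourier 50 (2000).
\bibitem[Sh]{Sh} P. Shan, \emph{Graded decomposition matrices of $v$-Schur algebras via Jantzen filtration}, Represent. Theory 16 (2012).
\bibitem[S1]{S1} W. Soergel, \emph{Kazhdan-Lusztig polynomials and a combinatoric for tilting modules}, Represent. Theory 1 (1997).
\bibitem[S2]{S2} W. Soergel, \emph{Kazhdan-Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen}, J. Inst. Math. Jussieu 6 (2007).
\bibitem[S3]{S3} W. Soergel, \emph{Andersen filtration and hard Lefschetz}, Geom. Funct. Anal. 17 (2008).
\bibitem[W]{W} G. Williamson, \emph{Local Hodge theory of Soergel bimodules}, Acta Math. 217 (2016).
\end{thebibliography}

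\end{document}
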